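\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\biboptions{numbers,sort&compress}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\FF}{\mathsf F}
\newcommand{\Kin}{\mathcal K}
\newcommand{\Res}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\skw}{skew}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\begin{frontmatter}
\title{Quantitative Homogenization and Global Lipschitz Estimates
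for Non-Dilute Suspensions of Moving Rigid Inclusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study rigid particles of size $\eps$ that move with the Stokes flow they disturb, at a fixed positive volume fraction. Initially the particles form a crystal with an arbitrary unit cell, up to arbitrary defects of small density. We prove that, on a time interval independent of $\eps$, the particles stay separated, the velocity is uniformly Lipschitz, and the coupled dynamics converges to a Stokes system whose viscosity is determined by an evolving microstructure. In a container, which includes the case of a sedimenting cloud, we obtain the rate $\eps^{1/2}$ in $L^\infty$. In a periodic box the convergence holds for as long as the limit system has a regular solution, with rate $\eps$ for a perfect initial crystal. No smallness of the volume fraction is assumed. The proof measures the loss of periodicity in a Morrey norm, and shows that the Stokes problem with rigid inclusions is uniformly solvable in that same norm.
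\end{abstract}
\end{frontmatter}

\section{Introduction}

\subsection{Geometric setting and the problem set-up}

Let $d\ge2$, and let $D_1,\dots,D_M\subset\R^d$ be bounded smooth domains with connected boundaries. Assume that the sets $\overline{D_j}+k$, $1\le j\le M$, $k\in\Z^d$, are pairwise disjoint, and put
\[
 D^\#=\bigcup_{j,k}(D_j+k),\qquad c_0=\sum_j|D_j|.
\]
The number $M$, the shapes and the volume fraction $c_0$ are fixed but otherwise arbitrary. We treat two settings. In both, $f(t,x)$ is a given smooth force and $\eps>0$ is small compared with $\Omega$.
\begin{enumerate}
\item[(C)] \emph{Container.} $\Omega$ is a bounded smooth domain. The suspension initially fills $\omega$, which is either $\Omega$ or a smooth open set $\omega\Subset\Omega$ surrounded by clear fluid. We fix $\varrho\in\R$ and $\gamma\in(0,1/2]$, and set $b_\eps=1$.
\item[(P)] \emph{Periodic box.} $\Omega=\omega=\T^d$, $1/\eps\in\mathbb N$, $\varrho=0$ and $\int f(t,\cdot)=0$. We fix $\gamma\in(0,1)$, and set $b_\eps=\eps^{1-\gamma}$. Here $H^1_0(\Omega)$ means $H^1(\T^d)$, and fluid velocities are normalized to have mean zero.
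\end{enumerate}

A \emph{particle} is the image of some $\eps D_j$ under a rigid motion. A union $P\subset\Omega$ of particles is \emph{$\delta$-separated} if the particles are at distance at least $\delta\eps$ from each other and from $\partial\Omega$. With $e(u)=\sym\nabla u$, let
\[
 V(P)=\{\psi\in H_0^1(\Omega;\R^d):\ \diver\psi=0,\ \ e(\psi)=0\text{ in }P\}.
\]
The microscopic problem is to find $P_\eps(t)$ and $u_\eps(t)\in V(P_\eps(t))$ such that
\begin{equation}\label{eq:micro}
 \int_\Omega 2e(u_\eps):e(\psi)=\int_\Omega(1+\varrho\mathbf 1_{P_\eps(t)})f\cdot\psi
 \qquad\forall\psi\in V(P_\eps(t)),
\end{equation}
\begin{equation}\label{eq:flow}
 P_\eps(t)=\Phi_\eps(t,P_\eps(0)),\qquad
 \partial_t\Phi_\eps=u_\eps(t,\Phi_\eps),\qquad\Phi_\eps(0,X)=X.
\end{equation}
This is the usual model of inertialess rigid particles in a viscous fluid, with all hydrodynamic interactions included. A constant $f$ and $\varrho\ne0$ describe sedimentation. The system is a smooth ordinary differential equation for the positions and orientations of the particles, and its solution continues as long as they remain separated.

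\smallskip\noindent\emph{Initial data.} For a function $g$ on $\Omega$, define
\begin{equation}\label{eq:norm}
 [g]_{X,r}=\Big(r^{-d}\int_{\Omega\cap B_r(X)}|g|^2\Big)^{1/2},\qquad
 \norm g_\eps=\sup_{X\in\overline\Omega,\ \eps\le r\le1}\Big(\frac r\eps\Big)^{\gamma}[g]_{X,r}.
\end{equation}
For $g(X,y)$ periodic in $y$, write $g^\eps(X)=g(X,X/\eps)$. Let $n(X,y)=\mathbf 1_\omega(X)\mathbf 1_{D^\#}(y)$. The distance of the initial configuration from the crystal is
\[
 \kappa_\eps=\norm{\mathbf 1_{P_\eps(0)}-n^\eps}_\eps .
\]
This quantity stays bounded if every particle is displaced by $O(\eps^{1+2\gamma})$. For $\gamma\le1/2$ it also stays bounded if particles are added, removed or rearranged at will within distance $O(\eps)$ of a fixed smooth hypersurface, such as $\partial\omega$.

\smallskip\noindent\emph{The limit system.} A \emph{state} is a tuple $Z=(L,g_1,\dots,g_M)$, where $L\in SL(d)$ and the $g_j$ are rigid motions, such that the sets $g_j(\overline{D_j})+Lk$ are pairwise disjoint. Let $P(Z)=\bigcup_{j,k}(g_j(D_j)+Lk)$, and let $\av\cdot$ denote the average over a period. For a trace-free matrix $E$, let $U(Z,E;\cdot)$ minimize $\av{|e(U)|^2}$ among the divergence-free fields $U$ that satisfy $e(U)=0$ in $P(Z)$ and for which $U(z)-Ez$ is $L\Z^d$-periodic with mean zero. Define the effective viscosity $\A(Z)$, acting on trace-free matrices, by
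\[
 \A(Z)E:E'=2\av{e(U(Z,E;\cdot)):e(U(Z,E';\cdot))}.
\]
Let $\mathcal G(Z)E$ be the rate of change of the state in this flow:
\[
 \dot L=EL,\qquad \dot g_j=U(Z,E;\cdot)\circ g_j\quad\text{on }D_j .
\]
In clear fluid we use the same definitions with no particles, so that $U=Ez$ and $\A E=2\sym E$. The limit system is
\begin{equation}\label{eq:macro}
 \left\{\begin{aligned}
 &-\diver\big(\A(Z\circ\varphi^{-1})\nabla\bar u\big)+\nabla\bar p
   =(1+\varrho c_0\mathbf 1_{\varphi(t,\omega)})f,\qquad\diver\bar u=0,\\
 &\ \partial_t\varphi=\bar u(t,\varphi),\qquad
  \partial_tZ=\mathcal G(Z)E,\qquad E(t,X):=\nabla\bar u(t,\varphi(t,X)),
 \end{aligned}\right.
\end{equation}
with $\bar u(t)\in H^1_0(\Omega)$, $\varphi(0,X)=X$ and $Z(0,X)=(I,\mathrm{id},\dots,\mathrm{id})$. Note that $L=\nabla\varphi$.

Fix $\alpha\in(0,1)$. The subscript ``pw'' refers to regularity on the closures of $\omega$ and of $\Omega\setminus\overline\omega$. A solution of \eqref{eq:macro} is \emph{regular} on $[0,T]$ if $\varphi\in C^1_tC^{2,\alpha}_{\rm pw}$, $Z\in C^1_tC^{1,\alpha}_{\rm pw}$ and $\bar p\circ\varphi\in C_tC^{1,\alpha}_{\rm pw}$. A unique regular solution exists for some $T>0$ (Proposition~\ref{prop:macro}). It determines the flow inside the cell attached to $X$:
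\begin{equation}\label{eq:Theta}
 \partial_t\Theta=U(Z(t,X),E(t,X);\Theta),\qquad\Theta(0,X,y)=y,\qquad \FF:=\nabla_y\Theta .
\end{equation}

\subsection{Motivation and background}

For inclusions in prescribed positions, the theory is well developed. Duerinckx and Gloria proved homogenization and large-scale regularity for random rigid particles in steady Stokes flow \cite{DG21,DG22}, and recently applied this theory to the mean settling speed \cite{DG26}. Liu and Du \cite{LD} obtained an $O(\eps^{1/2})$ rate and a global Lipschitz estimate for linear elasticity with periodic rigid inclusions. Their estimate also bounds the rotation of every particle. Wang \cite{Wang} treats related Lam\'e--Stokes systems. At each fixed time, \eqref{eq:micro} is an incompressible problem of this kind.

In a suspension, however, the geometry is itself an unknown. The derivations of macroscopic dynamics known to us all let the volume fraction tend to zero. This is so for the transport--Stokes limit \cite{JO,Hofer,Mech}, for the Einstein correction to the dynamics \cite{HS}, for Doi-type models \cite{Duer}, and for many small bodies in a Navier--Stokes fluid \cite{FRZ}. Already at first order in the volume fraction, the particle density does not determine the evolution of the orientations \cite{HMS}. A non-dilute limit must therefore keep track of the microstructure.

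L\'evy and Sanchez-Palencia \cite{LSP} derived a model of the type \eqref{eq:macro} in 1983 by formal two-scale expansion; see also \cite{AZB}. The equation $\partial_tZ=\mathcal G(Z)E$ is the dynamics of a sheared periodic cell, as used in simulations \cite{BB}. To our knowledge, neither this model nor any other has been rigorously derived from \eqref{eq:micro}--\eqref{eq:flow} at a fixed volume fraction.

\subsection{Main results}

Throughout, we fix a regular solution of \eqref{eq:macro} on $[0,T]$ and a number $\delta_0>0$, and we assume that $P_\eps(0)$ is $\delta_0$-separated. Constants may depend on these data, but never on $\eps$ or on $P_\eps(0)$.

\begin{theorem}\label{thm:short}
In either setting, for every $\kappa_0>0$ there are $T_0\in(0,T]$ and $C$ with the following property. If $\kappa_\eps\le\kappa_0$, then \eqref{eq:micro}--\eqref{eq:flow} has a solution on $[0,T_0]$. On this interval the particles are $C^{-1}$-separated, and
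\begin{align}
 \norm{\nabla u_\eps}_{L^\infty(\Omega)}&\le C,\label{eq:Lip}\\
 \norm{u_\eps-\bar u}_{L^\infty(\Omega)}+\norm{\Phi_\eps-\varphi}_{L^\infty(\Omega)}
 &\le C\eps^\gamma(\kappa_\eps+b_\eps),\label{eq:rate}\\
 \norm{\nabla\Phi_\eps-\FF^\eps}_\eps+\norm{\partial_t(\nabla\Phi_\eps-\FF^\eps)}_\eps
 &\le C(\kappa_\eps+b_\eps).\label{eq:twoscale}
\end{align}
\end{theorem}

For a crystal trimmed along $\partial\omega$ we may take $\gamma=1/2$. Then \eqref{eq:rate} is of order $\eps^{1/2}$, and \eqref{eq:twoscale} gives the same order in $L^2$ for the two-scale expansion of the gradients.

\begin{theorem}\label{thm:long}
In setting {\rm(P)} there is $\mu_0>0$ such that, if $\kappa_\eps+b_\eps\le\mu_0$, the conclusions of Theorem~\ref{thm:short} hold on the whole interval $[0,T]$. In particular, for a perfect initial crystal,
\[
 \sup_{0\le t\le T}\big(\norm{u_\eps-\bar u}_{L^\infty}+\norm{\Phi_\eps-\varphi}_{L^\infty}\big)\le C\eps .
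\]
\end{theorem}

In general, the limit can fail before time $T$ only through a loss of the Lipschitz bound.

\begin{theorem}\label{thm:cont}
In either setting, suppose that $\kappa_\eps\le\kappa_0$, that the microscopic solution exists on $[0,T_1]\subset[0,T]$, and that $\int_0^{T_1}\norm{\nabla u_\eps}_{L^\infty}\,dt\le A$. Then the conclusions of Theorem~\ref{thm:short} hold on $[0,T_1]$, with $C=C(\kappa_0,A)$.
\end{theorem}

\begin{remark}
For one ball of radius $a$ per cell, $\A$ depends only on $L$, and the state condition is $|Lk|>2a$ for $k\ne0$. The limit is then a fluid whose viscosity is a function of its deformation gradient. Theorem~\ref{thm:long} reaches arbitrarily large strains. For example, a smooth shear flow $\bar u=h(t,x_d)e_1$ has $|Lk|\ge1$ at all times. If $h$ has mean zero, it is a global regular solution with $f=-\diver(\A\nabla\bar u)$, for every $a<1/2$.
\end{remark}

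\begin{remark}
The unit cell may contain any finite disordered sample, but the constants depend on the sample. We do not treat stationary random initial data or inertia. In a container, we do not claim that the particles near $\partial\omega$ stay uniformly separated beyond $T_0$.
\end{remark}

\subsection{Main contribution}

A Lipschitz bound on $u_\eps$ keeps the particles apart. The static estimate cannot simply be integrated in time, however, because its proof uses periodicity and the flow destroys periodicity at once. Nor is it enough to know that the geometry stays uniformly close to a periodic one. The response of $\nabla u_\eps$ to a change of geometry is a singular integral, and on $L^\infty$ such an operator loses a factor $|\log\eps|$.

We therefore look for a class of geometries that both yields a Lipschitz estimate and is preserved by the dynamics. The norm \eqref{eq:norm} defines such a class. At $r=\eps$ it controls each cell individually. Its decay in $r/\eps$ removes the logarithm, yet is slow enough to admit boundary layers of amplitude one. Our central estimate, Proposition~\ref{prop:morrey}, says that if the geometry is at finite distance from a locally periodic one in this norm, then the Stokes problem with rigid inclusions is solvable in the same norm, uniformly in $\eps$. This distance does not have to be small.

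\subsection{Strategy of the proof}

We pull \eqref{eq:micro} back by the true flow. The particles then stand still, and the evolving geometry is encoded in the coefficient $F=\nabla\Phi_\eps$. The two-scale approximation solves the resulting equation up to a residual bounded by $F-\FF^\eps$ and the initial defects. The Morrey estimate bounds the error in the velocity gradient by this residual. Since the time derivative of $F-\FF^\eps$ is essentially that error, Gronwall's inequality closes the argument.

Several tools are borrowed. Rigidification and the extension of the stress through the particles follow \cite{DG22,LD}, and the estimate at scale $\eps$ follows \cite{LD}. The compactness method is due to Avellaneda and Lin \cite{AL}; see \cite{GS} for Stokes systems. Oscillating test functions are from \cite{MT}. For stability arguments in Lagrangian variables see \cite{DM}, and for static homogenization with defects see \cite{BLL}.

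\subsection{Organization of the article}

Section~\ref{sec:cell} treats the cell problem and the limit system. Section~\ref{sec:rigid} contains estimates valid for all separated configurations. Section~\ref{sec:morrey} proves the Morrey estimate, and Section~\ref{sec:proofs} proves the three theorems.

\section{The cell problem and the limit dynamics}\label{sec:cell}

\subsection{Preliminaries}

The divergence of a matrix field acts on its second index. Besides Korn's inequality and the div--curl lemma \cite{MT}, we use the following classical facts.
\begin{enumerate}
\item[(B)] On a bounded Lipschitz domain or a torus, each $g\in L^2$ with mean zero equals $\diver\psi$ for some $\psi\in H^1_0$ with $\norm{\nabla\psi}_{L^2}\le C\norm g_{L^2}$. The constant is scale invariant. It is uniform over domains of diameter at most $2r$ that are star-shaped with respect to a ball of radius $cr$ \cite[Section III.3]{Galdi}.
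\item[(S)] Consider a Stokes system with no-slip condition, whose viscosity tensor is coercive on trace-free symmetric matrices. If the tensor is $C^{1,\alpha}$ on each side of a $C^{2,\alpha}$ interface, the Schauder estimates hold, with velocity in $C^{2,\alpha}_{\rm pw}$ and pressure in $C^{1,\alpha}_{\rm pw}$. Suppose the tensor is constant on each side of a hyperplane, or constant in a half-space with no slip on its boundary. Then the gradient and the stress of a force-free solution are bounded on $B_{1/2}$ by their $L^2$ norms on $B_1$, uniformly in the position of the hyperplane \cite{ADN,GM,DLX}.
\end{enumerate}

Put $\Gamma=\partial\Omega\cup\partial\omega$, and
\[
 \zeta_\eps=\min\{1,\dist(\cdot,\Gamma)/\eps\},\qquad
 \ell_\eps=\eps+\mathbf 1_{\{\dist(\cdot,\Gamma)<\eps\}} .
\]
In setting (P), $\zeta_\eps=1$ and $\ell_\eps=\eps$. Directly from \eqref{eq:norm},
\begin{equation}\label{eq:elem}
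 \norm g_{L^2}\le C\eps^\gamma\norm g_\eps,\qquad
 \norm g_\eps\le C\eps^{-\gamma}\norm g_{L^\infty},\qquad
 \norm{\ell_\eps}_\eps\le Cb_\eps .
\end{equation}

\begin{lemma}\label{lem:elem}
{\rm(i)} If $q\in H^1_0(\Omega)$ is Lipschitz, then
\[
 \norm q_{L^\infty}\le C\big(\eps^\gamma\norm{\nabla q}_\eps+\eps\norm{\nabla q}_{L^\infty}\big),
\]
with the additional term $|\int q|$ on the right in setting {\rm(P)}.

{\rm(ii)} Every $g\in L^2(\Omega;\R^d)$, with mean zero in setting {\rm(P)}, can be written as $\diver G$ with $\norm G_\eps\le C\norm g_\eps$.
\end{lemma}

\begin{proof}
Extend functions by zero in setting (C). The averages of $q$ on $B_r(X)$ and $B_{r/2}(X)$ differ by at most $Cr[\nabla q]_{X,r}\le C\eps^\gamma r^{1-\gamma}\norm{\nabla q}_\eps$. Sum over dyadic $r\in[\eps,1]$. Use Poincar\'e's inequality at scale one and the Lipschitz bound below scale $\eps$. This proves (i).

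For (ii), take $G=\nabla\Delta^{-1}g$. On $\Omega$ this is a convolution with an integrable kernel. Letting the centres in \eqref{eq:norm} range over all of $\R^d$ gives an equivalent, translation invariant norm, so Minkowski's inequality applies.
\end{proof}

\subsection{The cell problem}

\begin{lemma}\label{lem:cell}
The field $U(Z,E;\cdot)$ exists and is unique. There is a symmetric, periodic, divergence-free field $S(Z,E;\cdot)$ such that
\[
 \dev S=2e(U)\quad\text{outside }P(Z),\qquad \av S=\A(Z)E .
\]
Both fields are linear in $E$. They are smooth in $(Z,z)$ up to the boundary, in the fluid and in the particles separately. The tensor $\A(Z)$ is symmetric, depends smoothly on $Z$, vanishes on skew matrices, and satisfies $\A(Z)E:E\ge2|\sym E|^2$.
\end{lemma}

\begin{proof}
A divergence-free linear field is the divergence of a skew-symmetric potential. Near each particle, subtract from $Ez$ the divergence of a cut-off potential centred at that particle. This gives a smooth competitor $U_0$ that is constant on each particle and locally smooth in $Z$. Korn's inequality and the Lax--Milgram theorem now give $U$. It solves the Stokes system in the fluid, and the force and torque on each particle vanish.

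Let $S$ be the Stokes stress in the fluid. In a particle, let $S=e(q)$, where $\diver e(q)=0$ and $e(q)$ has the same traction on the boundary as the fluid. This problem is solvable because force and torque vanish. Add a constant multiple of $I$ so that $\av{\tr S}=0$. With $U'=U(Z,E';\cdot)$,
\[
 \av S:E'=\av{S:\nabla U'}=2\av{e(U):e(U')},
\]
so $\av S=\A E$. The lower bound for $\A$ is Jensen's inequality, and $U=Ez$ when $E$ is skew.

For $Z$ near a state $Z_1$, cut-off functions give diffeomorphisms $T_Z$, smooth in $Z$, that intertwine the two lattices and move a neighborhood of each particle of $Z_1$ rigidly to its new position. The Piola transform $\psi\mapsto(\operatorname{cof}\nabla T_Z)^T\psi\circ T_Z$ preserves both incompressibility and rigidity. After this transform, $U-U_0$ solves a coercive problem on a fixed space, with data smooth in $Z$. It is therefore smooth in $Z$ with values in $H^1$. Elliptic regularity, applied to its $Z$-derivatives on the fixed domains, gives the stated smoothness.
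\end{proof}

The last paragraph, without periodicity, also proves that the velocities of the particles in \eqref{eq:micro} depend smoothly on their positions.

\subsection{The limit dynamics}

\begin{proposition}\label{prop:macro}
For some $T>0$, system \eqref{eq:macro} has a unique regular solution on $[0,T]$, up to the additive constant in the pressure.
\end{proposition}

\begin{proof}
Extend $\A$ and $\mathcal G$ smoothly to a neighborhood of the set of states in the ambient matrix space. Let $(\varphi,Z)$ be close to the initial value in $C^{2,\alpha}_{\rm pw}\times C^{1,\alpha}_{\rm pw}$, with $\varphi$ continuous and equal to the identity on $\partial\Omega$. Pull the Stokes system in \eqref{eq:macro} back by $\varphi$. Its coefficients lie in $C^{1,\alpha}_{\rm pw}$, its force lies in $C^{0,\alpha}_{\rm pw}$, and both are locally Lipschitz functions of $(\varphi,Z)$.

By (S), the solution $(\bar u\circ\varphi,\bar p\circ\varphi)\in C^{2,\alpha}_{\rm pw}\times C^{1,\alpha}_{\rm pw}$ is locally Lipschitz in $(\varphi,Z)$. So is $E=\nabla(\bar u\circ\varphi)(\nabla\varphi)^{-1}\in C^{1,\alpha}_{\rm pw}$. Thus \eqref{eq:macro} is an ordinary differential equation in a Banach space, and Picard's theorem applies. Since $\mathcal G(Z)E$ is tangent to the set of states, $Z$ remains a state.
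\end{proof}

\subsection{The two-scale flow}

The field $U$ is Lipschitz and divergence free. Hence $\Theta(t,X,\cdot)$ is bi-Lipschitz and preserves volume. From $U(z+Lk)=U(z)+ELk$ and the definition of $\mathcal G$, we obtain
\[
 \Theta=Ly+\theta(t,X,y)\quad\text{with $\theta$ periodic in $y$},\qquad
 \Theta(t,X,D^\#)=P(Z)\quad(X\in\omega).
\]
For a trace-free matrix $E'$, define the periodic fields
\[
 H^{E'}=\nabla_y\big(U(Z,E';\Theta)\big),\qquad \Sigma^{E'}=S(Z,E';\Theta)\FF^{-T}.
\]
Then $\partial_t\FF=H^E$. The two-scale Piola stress is
\[
 \Sigma=\Sigma^E-(\bar p\circ\varphi)\FF^{-T}.
\]
The flow \eqref{eq:Theta} preserves the closed fluid region and the closed particles, and $U$ is smooth on each of them. Consequently $\theta$, $\partial_t\theta$, $\FF$, $H^{E'}$, $\Sigma^{E'}$, $\Sigma$ and their first $X$-derivatives are bounded. They are uniformly continuous in $(t,X,y)$ on each of the regions cut out by $\partial\omega$ and $\partial D^\#$.

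\begin{lemma}\label{lem:means}
The fields $\Sigma^{E'}$ and $\FF^{-T}$ are divergence free in $y$, and
\[
 \av{H^{E'}}=E'L,\qquad\av{\Sigma^{E'}}=(\A E')L^{-T},\qquad\av{\FF^{-T}}=L^{-T}.
\]
Moreover, with $\av n=c_0\mathbf 1_\omega$,
\begin{equation}\label{eq:macroL}
 \int_\Omega\av\Sigma:\nabla\psi=\int_\Omega(1+\varrho\av n)f(t,\varphi)\cdot\psi\qquad\forall\psi\in H^1_0(\Omega).
\end{equation}
\end{lemma}

\begin{proof}
The first average follows because $U(Z,E';\Theta)-E'Ly$ is periodic. If $S_0$ is periodic and divergence free, then $S_0(\Theta)\FF^{-T}$ is divergence free, by a change of variables. For a constant matrix $H$, the field $H-HL^{-1}\FF$ is the gradient of a periodic function. Therefore
\[
 \av{S_0(\Theta)\FF^{-T}}:H=\av{S_0(\Theta)\FF^{-T}:HL^{-1}\FF}=\av{S_0}L^{-T}:H .
\]
Take $S_0=S$ and $S_0=I$. Equation \eqref{eq:macroL} is then the first equation of \eqref{eq:macro}, pulled back by $\varphi$.
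\end{proof}

\section{Rigidification and stress extension}\label{sec:rigid}

In this section $P$ is an arbitrary $\delta$-separated configuration, and constants may depend on $\delta$. Put
\[
 k(\psi)=|\diver\psi|+\mathbf 1_P|e(\psi)| .
\]
Let $O$ be either $\Omega$ or $\Omega\cap B_r(x)$, where $x\in\overline\Omega$ and $r\le r_0(\Omega)$. For small $r_0$, the latter sets are star-shaped with respect to a ball of radius $r/8$, so (B) holds uniformly. Let $O^+$ be the set of points of $\Omega$ within distance $(1+\max_j\operatorname{diam}D_j)\eps$ of $O$.

\begin{lemma}\label{lem:rigid}
For each $\psi\in H^1_0(O)$ there is $\widehat\psi\in V(P)$, vanishing outside $O^+$, such that $\norm{\nabla(\psi-\widehat\psi)}_{L^2}\le C\norm{k(\psi)}_{L^2}$.
\end{lemma}

\begin{proof}
Since $\int\diver\psi=0$, (B) reduces the proof to the case $\diver\psi=0$. For each particle $P_i$ that meets $O$, Korn's inequality gives an infinitesimal rigid motion $r_i$ with
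\[
 \norm{\nabla(\psi-r_i)}_{L^2(P_i)}+\eps^{-1}\norm{\psi-r_i}_{L^2(P_i)}\le C\norm{e(\psi)}_{L^2(P_i)}.
\]
Let $N_i$ be the $c\eps$-neighborhood of $P_i$. For small $c=c(\delta)$ these sets are disjoint, lie in $\Omega$, and the shells $N_i\setminus\overline{P_i}$ are smooth and connected. Extend $(\psi-r_i)|_{P_i}$ to a function in $H^1_0(N_i)$. Its flux through $\partial P_i$ vanishes, so (B) removes its divergence in the shell. The resulting field $q_i$ satisfies $\norm{\nabla q_i}_{L^2}\le C\norm{e(\psi)}_{L^2(P_i)}$, by scaling. Take $\widehat\psi=\psi-\sum_iq_i$.
\end{proof}

\begin{lemma}\label{lem:stress}
Let $w\in H^1_0(\Omega)$ and $G\in L^2(\Omega)$ satisfy $\int2e(w):e(\psi)=\int G:\nabla\psi$ for all $\psi\in V(P)$. Then
\begin{equation}\label{eq:energy}
 \norm{\nabla w}_{L^2(\Omega)}\le C\norm{|G|+k(w)}_{L^2(\Omega)} .
\end{equation}
Moreover, there is a symmetric field $\sigma$ on $O$ such that $\diver\sigma=\diver G$ in $O$, $\dev\sigma=2\dev e(w)$ in $O\setminus P$, and
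\[
 \norm\sigma_{L^2(O)}\le C\norm{|\nabla w|+|G|}_{L^2(O^+)} .
\]
\end{lemma}

\begin{proof}
For \eqref{eq:energy}, test with the field $\widehat w$ given by Lemma~\ref{lem:rigid} with $O=\Omega$, and use Korn's inequality.

The functional $\lambda(\psi)=\int G:\nabla\psi-2e(w):e(\psi)$ vanishes on $V(P)$. Hence, for $\psi\in H^1_0(O)$,
\[
 |\lambda(\psi)|=|\lambda(\psi-\widehat\psi)|\le C\norm{|\nabla w|+|G|}_{L^2(O^+)}\norm{k(\psi)}_{L^2(O)} .
\]
By the Hahn--Banach theorem, $\lambda(\psi)=\int_O-p\diver\psi+\mathbf 1_P\tau:e(\psi)$, where $\tau$ is symmetric and $p,\tau$ obey the required $L^2$ bound. Take $\sigma=2e(w)-pI+\mathbf 1_P\tau$.
\end{proof}

\begin{lemma}\label{lem:micro}
The solution $u$ of \eqref{eq:micro} for the configuration $P$ satisfies
\[
 \norm{\nabla u}_{L^\infty(\Omega)}\le C_\delta\Big(\sup_{x\in\overline\Omega}[\nabla u]_{x,\eps}+\eps\norm f_{L^\infty}\Big).
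\]
\end{lemma}

\begin{proof}
On a particle, $u$ equals an infinitesimal rigid motion $r_i$. The constant matrix $\nabla r_i$ is bounded by the root mean square of $\nabla u$ on that particle. A ball of radius $\min\{1,\delta\}\eps/4$ meets at most one particle or the wall, and not both. In its fluid part, $u-r_i$ (or $u$, if it meets no particle) solves the Stokes system with force $f$ and vanishes on the solid boundary. Apply the interior and boundary $W^{2,q}$ estimates with $q>d$ \cite[Sections IV.4--IV.5]{Galdi} at scale $\eps$, bounding the pressure by (B).
\end{proof}

\section{Large-scale Morrey estimate}\label{sec:morrey}

\subsection{Lagrangian formulation}

Let $F\in SL(d)$ and $s\in\{0,1\}$, where $s=1$ stands for a solid point. For a velocity gradient $H$ and a Piola stress $\Pi$, put $e_F(H)=\sym(HF^{-1})$ and
\begin{align*}
 \Kin_{F,s}(H)&=|\tr e_F(H)|+s|e_F(H)|,\\
 \Res_{F,s}(H,\Pi)&=|\skw(\Pi F^T)|+(1-s)\big|\dev\big(\sym(\Pi F^T)-2e_F(H)\big)\big| .
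\end{align*}
The first quantity measures the failure of the kinematic constraints, and the second that of the constitutive law. For $F,F'$ in a bounded subset of $SL(d)$,
\begin{equation}\label{eq:cont}
 \begin{split}
 |\Kin_{F,s}(H)-\Kin_{F',s'}(H)|&+|\Res_{F,s}(H,\Pi)-\Res_{F',s'}(H,\Pi)|\\
 &\le C(|F-F'|+|s-s'|)(|H|+|\Pi|),
 \end{split}
\end{equation}
and
\begin{equation}\label{eq:work}
 |\Pi:H'-2e_F(H):e_F(H')|\le C\Res_{F,s}(H,\Pi)|H'|+C\Kin_{F,s}(H')(|H|+|\Pi|).
\end{equation}
To check \eqref{eq:work}, write $\Pi:H'=\Pi F^T:H'F^{-1}$. The skew part of $\Pi F^T$ is controlled by $\Res$. If $s=1$, then $e_F(H')$ is controlled by $\Kin$. If $s=0$, split the symmetric parts into deviator and trace.

By Lemma~\ref{lem:cell}, the cell fields satisfy
\begin{equation}\label{eq:exact}
 \Kin_{\FF,n}(H^{E'})=0,\qquad\Res_{\FF,n}(H^{E'},\Sigma^{E'}+q\FF^{-T})=0\quad(q\in\R).
\end{equation}

Fix $\Lambda\ge1$. In the rest of this section, $t\in[0,T]$, $P_0$ is $\delta_0$-separated, and $\Phi$ is a volume-preserving homeomorphism of $\Omega$ that is rigid on each particle of $P_0$. In setting (C), $\Phi$ extends by the identity outside $\Omega$. We assume that $\Phi$ and $\Phi^{-1}$ are $\Lambda$-Lipschitz, so that $P=\Phi(P_0)$ is $\delta_0/\Lambda$-separated. Put
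\begin{equation}\label{eq:K}
 F=\nabla\Phi,\qquad m=\mathbf 1_{P_0},\qquad K=\norm{F-\FF^\eps(t)}_\eps+\norm{m-n^\eps}_\eps .
\end{equation}
Call $\psi\in H^1_0(\Omega)$ \emph{admissible} if $\Kin_{F,m}(\nabla\psi)=0$, which means that $\psi\circ\Phi^{-1}\in V(P)$. Suppose that $w\in H^1_0(\Omega)$ and $G\in L^2(\Omega)$ satisfy
\begin{equation}\label{eq:lin}
 \int_\Omega2e_F(\nabla w):e_F(\nabla\psi)=\int_\Omega G:\nabla\psi\qquad\text{for all admissible }\psi ,
\end{equation}
and set $h=|G|+\Kin_{F,m}(\nabla w)$. The function $w$ itself need not be admissible.

\begin{proposition}\label{prop:morrey}
There is $C=C(\Lambda)$ such that
\begin{align}
 \norm{\nabla w}_\eps&\le C(1+K)^{d/(2\gamma)}\norm h_\eps,\label{eq:M1}\\
 \norm{\nabla w}_\eps&\le C\norm h_\eps+C(1+K)\norm{\nabla w}_{L^\infty}.\label{eq:M2}
\end{align}
\end{proposition}

\subsection{One-step improvement}

\begin{lemma}\label{lem:onestep}
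There are $\tau,\eta\in(0,1/2)$, depending on $\Lambda$, with the following property. If $X\in\overline\Omega$ and
\[
 r\le\eta,\qquad\eps/r\le\eta,\qquad[F-\FF^\eps]_{X,r}+[m-n^\eps]_{X,r}\le\eta,
\]
then
\begin{equation}\label{eq:onestep}
 [\nabla w]_{X,\tau r}\le\tau^{-\gamma/2}[\nabla w]_{X,r}+\eta^{-1}[h]_{X,r}.
\end{equation}
\end{lemma}

\begin{proof}
We choose $\tau$ at the end, and the constants $C$ below do not depend on it. Suppose that \eqref{eq:onestep} fails for $\eta=1/\nu$, $\nu\to\infty$, with data indexed by $\nu$. Rescale $B_{r_\nu}(X_\nu)$ to $B_1$, and write $\Omega_\nu$ for the rescaled domain. Extend $w_\nu$ by zero outside $\Omega_\nu$, and normalize so that $\norm{\nabla w_\nu}_{L^2(B_1)}=1$. The left side of \eqref{eq:onestep} is then at most $\tau^{-d/2}$. Hence
\begin{equation}\label{eq:contra}
 \norm{h_\nu}_{L^2(B_1\cap\Omega_\nu)}\to0,\qquad
 \tau^{-d/2}\norm{\nabla w_\nu}_{L^2(B_\tau)}>\tau^{-\gamma/2}.
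\end{equation}

\emph{Step 1: compactness.} Let $\rho=1/(2\Lambda^2)$. In the original variables, apply Lemma~\ref{lem:stress} to $w\circ\Phi^{-1}$, with source $(GF^T)\circ\Phi^{-1}$, on $O=\Omega\cap B_{r/(2\Lambda)}(\Phi(X))$. For large $\nu$,
\[
 \Phi(\Omega\cap B_{\rho r}(X))\subset O\subset O^+\subset\Phi(\Omega\cap B_r(X)).
\]
Pulling back $\sigma$ to $(\sigma\circ\Phi)F^{-T}$ and rescaling, we get fields $\Pi_\nu$ on $B_\rho\cap\Omega_\nu$ with
\begin{equation}\label{eq:Pi}
 \norm{\Pi_\nu}_{L^2}\le C,\qquad\diver\Pi_\nu=\diver G_\nu,\qquad\Res_{F_\nu,m_\nu}(\nabla w_\nu,\Pi_\nu)=0 .
\end{equation}
Extend them by zero to $B_\rho$.

Pass to a subsequence along which $(t_\nu,X_\nu)\to(t_*,X_*)$, and along which the rescaled $\Gamma$ either converges to a hyperplane or leaves every compact set. Then $\Omega_\nu$ tends to a set $\Omega_*$, which is $\R^d$ or a half-space. The limit of $\partial\omega$ divides $\Omega_*$ into at most two phases.

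If $B_\rho\subset\Omega_\nu$ for all $\nu$, subtract from $w_\nu$ its mean on $B_\rho$. Otherwise we may assume that $\partial\Omega_\nu$ always meets $B_\rho$, and Poincar\'e's inequality applies without this subtraction. Thus, along a subsequence, $w_\nu\to w_0$ weakly in $H^1(B_\rho)$ and strongly in $L^2(B_\rho)$, and $\Pi_\nu\rightharpoonup\Pi_0$ in $L^2(B_\rho)$. Both limits vanish outside $\Omega_*$, and $\diver\Pi_0=0$ in $B_\rho\cap\Omega_*$.

\emph{Step 2: the limit equation.} Work in a compact subset of one phase of $B_\rho\cap\Omega_*$. Freeze the slow variables of $\FF,n,H^{E'},\Sigma^{E'},L,\A$ at their limits at $(t_*,X_*)$ from that phase. Evaluate the first four fields at the rescaled fast variable, and denote the results by $\FF_\nu,n_\nu,H'_\nu,\Sigma'_\nu$. They are bounded and periodic, with period $\eps_\nu/r_\nu\to0$, so they converge weakly to their averages.

By hypothesis and continuity in the slow variables, $F_\nu-\FF_\nu\to0$ and $m_\nu-n_\nu\to0$ in $L^2$. Hence \eqref{eq:cont} and \eqref{eq:exact} give
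\[
 \Kin_{F_\nu,m_\nu}(H_\nu')+\Res_{F_\nu,m_\nu}(H_\nu',\Sigma_\nu')\to0\quad\text{in }L^2 .
\]
By \eqref{eq:work}, \eqref{eq:contra} and \eqref{eq:Pi}, each of the products $\Pi_\nu:H'_\nu$ and $\Sigma'_\nu:\nabla w_\nu$ differs from $2e_{F_\nu}(\nabla w_\nu):e_{F_\nu}(H'_\nu)$ by a term that tends to zero in $L^1$. Similarly,
\[
 \FF_\nu^{-T}:\nabla w_\nu=\tr(\nabla w_\nu F_\nu^{-1})+(\FF_\nu^{-T}-F_\nu^{-T}):\nabla w_\nu\to0\quad\text{in }L^1 .
\]
The div--curl lemma applies to all three products. With Lemma~\ref{lem:means}, it yields
\[
 \tr(\nabla w_0L^{-1})=0,\qquad\Pi_0L^T:E'=\A E':\nabla w_0L^{-1}
\]
for every trace-free $E'$. Since $\A$ is symmetric, $\Pi_0L^T=\A(\nabla w_0L^{-1})-p_0I$ for some $p_0\in L^2$.

The rescalings of $\varphi(t_\nu,\cdot)$ converge to a bi-Lipschitz map $\varphi_*$ that is affine on each phase, with gradient $L$. Therefore $w_0\circ\varphi_*^{-1}$ solves a force-free Stokes system with constant viscosity on each phase, a flat interface, and no slip on a flat wall if there is one. The states $Z(t,X)$ range over a compact set, so the viscosities are uniformly elliptic. By (S),
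\begin{equation}\label{eq:limreg}
 \norm{\nabla w_0}_{L^\infty(B_{\rho/2})}+\norm{\Pi_0}_{L^\infty(B_{\rho/2})}\le C .
\end{equation}

\emph{Step 3: the energy on $B_\tau$.} Let $\tau<\rho/8$, and take $\xi\in C_c^\infty(B_{2\tau})$ with $0\le\xi\le1$, $\xi=1$ on $B_\tau$ and $|\nabla\xi|\le C/\tau$. Set $c=w_0(0)$ if $B_{3\tau}\subset\Omega_*$, and $c=0$ otherwise. In both cases $|w_0-c|\le C\tau$ on $B_{2\tau}$, and $\xi^2(w_\nu-c)\in H^1_0(B_\rho\cap\Omega_\nu)$ for large $\nu$. Test \eqref{eq:Pi} with this function and use \eqref{eq:work} and \eqref{eq:limreg}:
\begin{align*}
 \int2\xi^2|e_{F_\nu}(\nabla w_\nu)|^2&=\int\xi^2\,\Pi_\nu:\nabla w_\nu+o(1)\\
 &=-\int\Pi_0:\big((w_0-c)\otimes\nabla\xi^2\big)+o(1)\le C\tau^d+o(1).
\end{align*}
Korn's inequality in $\R^d$, applied in the deformed variables to the compactly supported field $\xi(w_\nu-c)$, gives
\[
 \int_{B_\tau}|\nabla w_\nu|^2\le C\int\xi^2|e_{F_\nu}(\nabla w_\nu)|^2+C\int|\nabla\xi|^2|w_\nu-c|^2\le C_*^2\tau^d+o(1).
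\]
Here $C_*$ depends neither on $\tau$ nor on the sequence. If $\tau$ is fixed so that $\tau^{-\gamma/2}>C_*$, this contradicts \eqref{eq:contra}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:morrey}]
Fix $X\in\overline\Omega$, and put
\[
 a(r)=(r/\eps)^\gamma[\nabla w]_{X,r},\qquad R=\eps\big((1+K)/\eta\big)^{1/\gamma}.
\]
By \eqref{eq:energy} in the deformed variables and \eqref{eq:elem}, $\norm{\nabla w}_{L^2}\le C\eps^\gamma\norm h_\eps$. Thus $a(r)\le C\norm h_\eps$ for $\tau\eta\le r\le1$. For $R\le r\le\eta$, the hypotheses of Lemma~\ref{lem:onestep} hold, so
\[
 a(\tau r)\le\tau^{\gamma/2}a(r)+\eta^{-1}\norm h_\eps .
\]
By iteration, $a(r)\le C\norm h_\eps$ for $R'\le r\le1$, where $R'=\min\{R,1\}$. For $\eps\le r\le R'$ we have the two bounds
\[
 a(r)\le(R/\eps)^{d/2}a(R'),\qquad a(r)\le C(R/\eps)^\gamma\norm{\nabla w}_{L^\infty}.
\]
The first gives \eqref{eq:M1}, and the second gives \eqref{eq:M2}.
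\end{proof}

\section{Lipschitz estimate and convergence of the dynamics}\label{sec:proofs}

We now take $\Phi=\Phi_\eps(t,\cdot)$ and $P_0=P_\eps(0)$, and define $F$, $m$ and $K(t)$ by \eqref{eq:K}. Then $K$ is continuous and $K(0)=\kappa_\eps$. Put
\[
 \Lambda(t)=\exp\int_0^t\norm{\nabla u_\eps}_{L^\infty}\,ds .
\]
The maps $\Phi$ and $\Phi^{-1}$ preserve volume and are $\Lambda(t)$-Lipschitz. In particular the particles are $\delta_0/\Lambda(t)$-separated, and the solution continues as long as $\Lambda(t)$ stays bounded. Define
\[
 \Phi^a=\varphi+\eps\zeta_\eps\theta^\eps,\qquad v=\partial_t\Phi=u_\eps\circ\Phi,\qquad
 v^a=\partial_t\Phi^a,\qquad w=v-v^a\in H^1_0(\Omega).
\]
The chain rule gives
\begin{equation}\label{eq:chain}
 |\nabla\Phi^a-\FF^\eps|+|\nabla v^a-\partial_t\FF^\eps|\le C\ell_\eps .
\end{equation}

\subsection{Consistency}

\begin{lemma}\label{lem:consistency}
Suppose that $\Lambda(t)\le\Lambda$. Then $w$ satisfies \eqref{eq:lin} for some $G$, and, with $C=C(\Lambda)$,
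\begin{equation}\label{eq:consistency}
 \norm h_\eps+\eps^{-\gamma}\norm{\Phi-\varphi}_{L^\infty}\le C(K+b_\eps).
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:elem}(i) to $\Phi-\Phi^a$. This function vanishes on $\partial\Omega$. In setting (P) its mean is $O(\eps)$, because the velocities have mean zero and both flows preserve volume. Since $\eps\le\eps^\gamma b_\eps$, \eqref{eq:chain} gives the bound on $\Phi-\varphi$.

Let $\beta=|F-\FF^\eps|+|m-n^\eps|+\ell_\eps$, so that $\norm\beta_\eps\le C(K+b_\eps)$. By \eqref{eq:cont}, \eqref{eq:exact} and \eqref{eq:chain},
\[
 \Kin_{F,m}(\nabla v^a)+\Res_{F,m}(\nabla v^a,\Sigma^\eps)\le C\beta .
\]
Since $v$ is admissible, $\Kin_{F,m}(\nabla w)\le C\beta$. By \eqref{eq:work}, the linear form $H'\mapsto\Sigma^\eps:H'-2e_F(\nabla v^a):e_F(H')$ has norm at most $C\beta$ on the subspace $\{\Kin_{F,m}=0\}$. Let $G_1$ be the element of that subspace which represents it. Pulling back \eqref{eq:micro}, we find that, for admissible $\psi$,
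\begin{equation}\label{eq:w1}
 \int2e_F(\nabla w):e_F(\nabla\psi)=\int(1+\varrho m)f(t,\Phi)\cdot\psi-\int\Sigma^\eps:\nabla\psi+\int G_1:\nabla\psi .
\end{equation}

Next introduce the flux corrector
\[
 B_{ijk}=\Delta_y^{-1}(\partial_{y_k}\Sigma_{ij}-\partial_{y_j}\Sigma_{ik}).
\]
It is skew in $(j,k)$, and $\partial_{y_k}B_{ijk}=\Sigma_{ij}-\av{\Sigma_{ij}}$ by Lemma~\ref{lem:means}. Since $\nabla_y\Delta_y^{-1}$ maps $L^\infty(\T^d)$ to $C^0(\T^d)$, both $B$ and $\nabla_XB$ are bounded on each phase. Hence
\[
 \Sigma_{ij}^\eps-\av{\Sigma_{ij}}=\partial_k(\eps\zeta_\eps B^\eps_{ijk})+(G_2)_{ij},\qquad|G_2|\le C\ell_\eps ,
\]
where the chain rule is justified by mollifying in $y$. The first term on the right is divergence free. By \eqref{eq:macroL}, the right side of \eqref{eq:w1} therefore equals $\int(G_1-G_2):\nabla\psi+\int g\cdot\psi$, with
\[
 g=(1+\varrho m)\big(f(t,\Phi)-f(t,\varphi)\big)+\varrho(m-n^\eps)f(t,\varphi)+\varrho(n^\eps-\av n)f(t,\varphi).
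\]
Write $\mathbf 1_{D^\#}-c_0=\diver_yq$ with $q$ bounded and periodic. The last term of $g$ is then
\[
 \diver\big(\eps\varrho\zeta_\eps\mathbf 1_\omega f(t,\varphi)\otimes q^\eps\big)+O(\ell_\eps).
\]
Thus $g=\diver G_3+g'$, where $|G_3|\le C\eps$ and $|g'|\le C(|\Phi-\varphi|+\beta)$. In setting (P), $g'=f(t,\Phi)-f(t,\varphi)$ has mean zero. By Lemma~\ref{lem:elem}(ii) and \eqref{eq:elem}, $g'=\diver G_4$ with $\norm{G_4}_\eps\le C(K+b_\eps)$. Take $G=G_1-G_2-G_3-G_4$.
\end{proof}

\subsection{Stability}

Since $\partial_tF=\nabla v$, \eqref{eq:chain} gives
\begin{equation}\label{eq:Kevol}
 K(t)\le\kappa_\eps+\int_0^t\big(\norm{\nabla w}_\eps+Cb_\eps\big)\,ds .
\end{equation}

\begin{lemma}\label{lem:stability}
Suppose that the solution exists on $[0,T_1]\subset[0,T]$, and that $\Lambda(t)\le\Lambda$ and $K(t)\le K_1$ there. Then
\[
 K+\norm{\nabla w}_\eps\le C(\kappa_\eps+b_\eps)
\]
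and \eqref{eq:Lip}--\eqref{eq:twoscale} hold on $[0,T_1]$, with $C=C(\Lambda,K_1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:M1} and Lemma~\ref{lem:consistency}, $\norm{\nabla w}_\eps\le C(K+b_\eps)$. Inserting this in \eqref{eq:Kevol} and applying Gronwall's inequality gives the first claim. With \eqref{eq:chain}, it also gives \eqref{eq:twoscale}.

We have $\nabla u_\eps\circ\Phi=(\nabla v^a+\nabla w)F^{-1}$, and $\nabla v^a$ is bounded. The preimage under $\Phi$ of a ball of radius $\eps$ is covered by $C$ balls of radius $\eps$. Hence $[\nabla u_\eps]_{x,\eps}\le C(1+\norm{\nabla w}_\eps)\le C$, and Lemma~\ref{lem:micro} yields \eqref{eq:Lip}.

Consequently $\nabla w$ is bounded. In setting (P), the mean of $w$ is $O(\eps)$. So Lemma~\ref{lem:elem}(i) gives $\norm w_{L^\infty}\le C\eps^\gamma(\kappa_\eps+b_\eps)$. Finally,
\[
 |u_\eps\circ\Phi-\bar u\circ\Phi|\le|w|+C\eps+\norm{\nabla\bar u}_{L^\infty}|\Phi-\varphi| ,
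\]
and \eqref{eq:rate} follows from \eqref{eq:consistency}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
As long as $\Lambda(t)\le2$ and $K(t)\le\kappa_0+1$, Lemma~\ref{lem:stability} and \eqref{eq:Kevol} give
\[
 \Lambda(t)\le e^{Ct},\qquad K(t)\le\kappa_0+Ct,
\]
with $C=C(\kappa_0)$. Choose $T_0\le T$ with $CT_0\le1/2$. Both bounds are then strictly improved on $[0,T_0]$. By continuity, the solution exists and satisfies them on that whole interval. Lemma~\ref{lem:stability} gives the conclusions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
Here $\Lambda(t)\le e^A$, and $\norm{\nabla w}_{L^\infty}\le C(1+\norm{\nabla u_\eps}_{L^\infty})$. By \eqref{eq:M2}, \eqref{eq:consistency} and \eqref{eq:Kevol},
\[
 K(t)\le\kappa_0+C\int_0^t(1+\norm{\nabla u_\eps}_{L^\infty})(1+K)\,ds .
\]
Gronwall's inequality bounds $K$ in terms of $\kappa_0$ and $A$, and Lemma~\ref{lem:stability} applies.
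\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
We first fix constants that depend only on the limit solution. Let $\Lambda_0$ be a common Lipschitz constant of the maps $\Theta(t,X,\cdot)$ and their inverses. Let $A_0$ bound $|\nabla_zU(Z(t,X),E(t,X);\cdot)|$. With $C_\delta$ from Lemma~\ref{lem:micro}, put
\[
 \delta_1=\frac{\delta_0}{2\Lambda_0},\qquad
 A_1=C_{\delta_1}\big(|B_1|^{1/2}A_0+1+\norm f_{L^\infty}\big),\qquad\Lambda=2e^{A_1T}.
\]
Let $\mu=\kappa_\eps+b_\eps$, and note that $\eps\le\mu$. Consider an interval $[0,T_1]\subset[0,T]$ on which the solution exists, $\Lambda(t)\le\Lambda$ and $K\le1$. By Lemma~\ref{lem:stability}, $K+\norm{\nabla w}_\eps\le C_\Lambda\mu$ there. We show that, for small $\mu$, the particles are $\delta_1$-separated and $\norm{\nabla u_\eps}_{L^\infty}\le A_1$.

Lift the torus to $\R^d$, and let $X,X'$ belong to different initial particles, so that $|X-X'|\ge\delta_0\eps$. If $|X-X'|\ge\Lambda\delta_1\eps$, their images are at least $\delta_1\eps$ apart. Otherwise consider
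\[
 q=\Phi-\eps\Theta(t,X,\cdot/\eps)\qquad\text{on }B_{(1+\Lambda\delta_1)\eps}(X).
\]
Its gradient is bounded by $C_\Lambda$ and has mean square at most $C_\Lambda\mu^2$. The embedding $W^{1,2d}\subset C^0$ shows that the oscillation of $q$ is at most $C_\Lambda\eps\mu^{1/d}$. Hence, for small $\mu$,
\[
 |\Phi(X)-\Phi(X')|\ge\frac{\delta_0\eps}{\Lambda_0}-C_\Lambda\eps\mu^{1/d}\ge\delta_1\eps .
\]

Next, $(\partial_t\FF)\FF^{-1}=\nabla_zU\circ\Theta$, so \eqref{eq:chain} gives
\[
 |\nabla u_\eps\circ\Phi|\le A_0+C_\Lambda\big(|\nabla w|+|F-\FF^\eps|+\eps\big).
\]
Since $\Phi$ preserves volume, $[\nabla u_\eps]_{x,\eps}\le|B_1|^{1/2}A_0+C_\Lambda\mu$ for every $x$. For small $\mu$, Lemma~\ref{lem:micro} with $\delta=\delta_1$ gives $\norm{\nabla u_\eps}_{L^\infty}\le A_1$.

Thus, if $\mu\le\mu_0$ with $\mu_0$ small, we have $\Lambda(t)\le\Lambda/2$ and $K\le1/2$ on $[0,T_1]$. By continuity, the solution exists and satisfies these bounds on $[0,T]$. Lemma~\ref{lem:stability} gives the conclusions. For a perfect crystal $\kappa_\eps=0$, and the right side of \eqref{eq:rate} is $C\eps^\gamma b_\eps=C\eps$.
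\end{proof}

\end{document}
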